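# Quantum Query Lower Bounds for Submodular Minimization via LeadingOnes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many queries a quantum algorithm needs to minimize a submodular function on $n$ elements. Lee, Santha, and Zhang asked for an instance that requires $\Omega(n)$ evaluations. We obtain such instances from the LeadingOnes guessing game. The bound holds even for exponentially small success probability, and even if one query returns the values on an entire maximal chain. For chain queries it is optimal up to a logarithmic factor. We also prove a lower bound of $\Omega(\sqrt{n\min\{n,\log M\}})$ evaluations for integer values bounded by $M\ge n^3$, and one of $\Omega(n^{3/2})$ under a parity constraint. The quantum query complexity of LeadingOnes with a hidden permutation is $\Theta(n)$.

## 1 Introduction

In the query model, an optimization algorithm sees its objective only through an oracle and pays only for oracle calls. One of the central problems in this model is submodular function minimization (SFM), which contains minimum cut and matroid intersection as special cases.

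Lower bounds for quantum algorithms have been elusive here, because one query in superposition can reveal many numbers at once. Counting information therefore proves little. We use instead a secret that can only be uncovered in a fixed order.

### 1.1 Problem Description and Summary of Main Results

A function $F:2^{[n]}\to\mathbb Z$ is *submodular* if $F(S)+F(T)\ge F(S\cap T)+F(S\cup T)$ for all $S,T$. We consider two kinds of queries.

- An *evaluation query* names a set $S$ and returns $F(S)$.
- A *chain query* names an ordering of $[n]$ and returns the values of $F$ on all of its $n+1$ prefixes.

One chain query gives both the value and a subgradient of the Lovász extension of $F$ at any chosen point. Unless stated otherwise, algorithms must succeed with probability at least $2/3$.

**Theorem 1.1.** *There is a family of submodular functions on $n$ elements, with values in $\{0,\dots,5^{\lfloor n/2\rfloor}\}$, for which every quantum algorithm needs at least $n/30-2$ queries to find a minimizer, or to compute the minimum value. An algorithm making at most $n/40$ queries finds a minimizer with worst-case probability $2^{-\Omega(n)}$. These statements hold for evaluation queries and for chain queries.*

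This answers the question of Lee, Santha, and Zhang [14, Section 7]. Jiang's classical algorithm [12] uses $O(n\log n)$ chain queries. Quantum algorithms can therefore save at most a logarithmic factor in the worst-case number of chain queries.

We obtain three further results.

1. For integer values in $[0,M]$ with $M\ge n^3$, SFM needs $\Omega(\sqrt{n\min\{n,\log M\}})$ quantum evaluation queries (Theorem 6.1).
2. Minimizing over the sets that meet a given set in an odd number of elements needs $\Omega(n^{3/2})$ quantum evaluation queries (Theorem 6.2).
3. The HiddenPermutation game of Afshani et al. [1] has quantum query complexity $\Theta(n)$ (Theorem 4.1). Its deterministic and randomized complexities are $\Theta(n\log n)$ and $\Theta(n\log\log n)$ [1], so the three models have three different orders.

We do not determine the evaluation complexity of SFM, classically or quantumly. The linear bound uses values with $\Theta(n)$ bits, and for polynomially bounded values we prove only $\Omega(\sqrt{n\log n})$.

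### 1.2 Origin of the Problem and Related Work

Grötschel, Lovász, and Schrijver [9] showed that SFM is solvable in polynomial time. Jiang [12] reduced the number of evaluations to $O(n^2\log n)$, and Ene and Nguyen [6] reached this bound in strongly polynomial time.

For deterministic algorithms, Graur et al. [8] proved a lower bound of about $2n$ evaluations. Chakrabarty, Graur, Jiang, and Sidford [4] raised it to $\Omega(n\log n)$. They also showed that randomized algorithms with polynomially many queries per round need $\Omega(n/\log n)$ rounds. A classical $\Omega(n)$ bound for subgradient queries is given in [5].

Hamoudi et al. [10] gave a quantum algorithm for approximate SFM. Lee, Santha, and Zhang [14] showed that graph connectivity, a source of classical lower bounds, is easy with quantum cut queries. They noted that no nontrivial quantum lower bound for SFM was known and posed the linear bound as a challenge.

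LeadingOnes is a benchmark from evolutionary computation, and [1] determined the classical complexity of its version with a hidden bit order. For a known order, Xu, Zhang, and Li [16] gave a linear-query quantum algorithm for learning a string from common-prefix queries.

The closest precursor of our construction is [4]. The idea of a submodular function in which an error in one layer hides all later layers is theirs. Section 3 adapts it to single bits and to chain queries. Our potential function follows the multiplicative adversary method [15]. Hybrid arguments for secrets that are revealed in sequence appear in [7]. Such arguments make each stage nearly impossible to guess, which here would take logarithmically many elements per stage. Our stages have two elements and can be guessed with probability $1/2$. Handling such stages is what gives a linear bound.

## 2 Preliminaries

We identify subsets of $[n]$ with strings in $\{0,1\}^n$ and write $[\mathcal E]$ for the indicator of a condition $\mathcal E$. A function is submodular if and only if each of its restrictions to two bits satisfies
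$$F(0,0)+F(1,1)\le F(0,1)+F(1,0).\tag{1}$$

In HiddenPermutation, the secret is a string $z\in\{0,1\}^n$ together with a permutation $\pi$ of $[n]$. The *score* of a query $x$ is the largest $s$ such that $x_{\pi(j)}=z_{\pi(j)}$ for all $j\le s$. The task is to identify $(z,\pi)$. We write $\operatorname{lcp}(x,y)$ for the length of the longest common prefix of two strings.

A quantum query algorithm alternates oracle calls with unitaries that do not depend on the input, and ends with a measurement. An oracle call adds the answer to an answer register, modulo a sufficiently large fixed integer.

All our hard instances have the following form. A *prefix oracle* for a secret $y\in\{0,1\}^m$ is a unitary
$$O_y=\sum_{x\in X}|x\rangle\langle x|\otimes V_{x,\operatorname{lcp}(g(x),y)}.$$
Here $X$ is a finite set of queries, $g:X\to\{0,1\}^m$ assigns a *guess* to each query, and the $V_{x,\ell}$ are unitaries. Neither $g$ nor the $V_{x,\ell}$ depend on $y$. Controlled and inverse calls are covered by enlarging $X$.

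In Section 6 we use the following consequence of the tightness and composition theorems for the general adversary bound [11, 13]. Here $Q$ denotes bounded-error quantum query complexity.

**Fact 2.1.** *Let $h$ be a partial Boolean-valued function on strings over a finite alphabet. Computing the AND of $h$ on $k$ separate inputs takes $\Omega(\sqrt k\,Q(h))$ quantum queries, where the implied constant is absolute.*

## 3 From LeadingOnes to Submodular Functions

Call nonnegative integers $w(p,q)$, for $1\le p<q\le n$, *admissible* if, with
$$U_q:=1+\sum_{j>q}w(q,j),$$
they satisfy

- (W1) $w(p,q)\ge w(r,q)$ whenever $p<r<q$;
- (W2) $w(q-1,q)\ge U_q$ for $2\le q\le n$.

By (W1), we have $U_1\ge U_2\ge\dots\ge U_n=1$.

Fix a secret $(z,\pi)$ and a bit $c$. Set $F(z):=c$. For $x\ne z$ with score $p-1$, set
$$F(x):=1+\sum_{q>p}w(p,q)\,[x_{\pi(q)}=z_{\pi(p)}].\tag{2}$$

**Lemma 3.1.** *For admissible weights, $F$ is submodular, takes values in $[0,U_1]$, and has minimum $c$. If $c=0$, then $z$ is its only minimizer.*

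*Proof.* Only submodularity needs an argument. After renaming positions, $\pi$ is the identity. Fix $p<q$ and all bits other than $x_p$ and $x_q$. Write $F(\alpha,\beta)$ for the value at $x_p=\alpha$, $x_q=\beta$. With $b=z_p$, inequality (1) is equivalent to
$$F(b,b)-F(b,1-b)\le F(1-b,b)-F(1-b,1-b).\tag{3}$$
Let $r$ be the first position outside $\{p,q\}$ at which $x$ and $z$ differ, with $r=\infty$ if there is none.

If $r<p$, all four strings have score $r-1$. Then (2) is affine in $(x_p,x_q)$, and (3) is an equality.

Now let $r>p$. Both strings on the right of (3) have score $p-1$, so the right side equals $w(p,q)$.

- If $r<q$, the left side is $\pm w(r,q)$, which is at most $w(p,q)$ by (W1).
- If $r>q$, both strings on the left have score at least $q-1$, so their values lie in $[0,U_q]$. The left side is then at most $U_q\le w(q-1,q)\le w(p,q)$. ∎

The lemma already transfers the classical lower bound of [1] to SFM.

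**Corollary 3.2.** *Randomized SFM needs $\Omega(n\log\log n)$ evaluation queries.*

*Proof.* The weights $w(p,q)=n^{n-p}$ are admissible. Take $c=0$, a uniformly random $\pi$, and $z_{\pi(j)}=j\bmod 2$. By [1, Section 5], identifying a secret from this distribution takes $\Omega(n\log\log n)$ score queries in expectation.

For these secrets, a score of $p-1$ determines $z_{\pi(p)}$ and the number of ones among $x_{\pi(1)},\dots,x_{\pi(p)}$. Thus $F(x)$ can be computed from the score and the number of ones in $x$.

Given an SFM algorithm with $T$ queries, repeat it until its output has score $n$. This finds $z$ with at most $\frac32(T+1)$ expected queries. Flipping each bit of $z$ in turn reveals $\pi$ with $n$ more queries. Hence $T=\Omega(n\log\log n)$. ∎

For the quantum bounds we use a smaller family. Let $n=2m$, and call $\{2i-1,2i\}$ the $i$th *pair*. For $y\in\{0,1\}^m$, let $z$ be the indicator of
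$$R_y:=\{2i-y_i: i\in[m]\}.$$
Let $\pi$ list the pairs in order, with the element of $R_y$ first in each pair. For $p<q$ with $\lceil q/2\rceil=i$, put
$$w(p,q):=\begin{cases}5^{m-i}&\text{if }\lceil p/2\rceil=i,\\ 2\cdot5^{m-i}&\text{if }\lceil p/2\rceil<i.\end{cases}$$

Condition (W1) is clear. Since $\sum_{j=i+1}^m4\cdot5^{m-j}=5^{m-i}-1$, we have $U_{2i}=5^{m-i}$ and $U_{2i-1}=2\cdot5^{m-i}$. So (W2) holds with equality. Denote the resulting function by $F_{y,c}$. Its values are at most $5^m$.

**Lemma 3.3.** *For each fixed $c$, the chain oracle and the evaluation oracle of $F_{y,c}$ are prefix oracles for $y$. The guess map does not depend on $c$, and an answer depends on $c$ only if the guess equals $y$.*

*Proof.* Suppose that $i$ is the first pair on which a set $S$ differs from $R_y$. Then $F_{y,c}(S)$ is determined by $S$ and $y_1,\dots,y_i$. Indeed, these data determine $p$, $z_{\pi(p)}$, and the contribution of pair $i$ to (2). The two elements of each later pair have equal weight, so their order under $\pi$ does not matter.

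For an ordering $\sigma$, let $g(\sigma)_i$ be the bit for which $2i-g(\sigma)_i$ precedes its partner in $\sigma$. Let $\ell=\operatorname{lcp}(g(\sigma),y)$.

If $\ell<m$, then $\sigma$ and $\ell$ determine $y_1,\dots,y_{\ell+1}$. In pair $\ell+1$, the element outside $R_y$ comes first in $\sigma$. Hence every prefix of $\sigma$ differs from $R_y$ on this pair. By the first paragraph, all prefix values are determined by $\sigma$ and $\ell$.

If $\ell=m$, then $y=g(\sigma)$, so the answer is determined by $\sigma$ and $c$.

For an evaluation query $S$, use the guess of a fixed ordering that has $S$ as a prefix. ∎

## 4 The Quantum Strategy

**Theorem 4.1.** *HiddenPermutation has quantum query complexity $\Theta(n)$. The secret can be identified with certainty using $3n$ queries.*

*Proof.* Suppose that $\pi(1),\dots,\pi(s)$ and the bits of $z$ at these positions are known. Fix these bits correctly and put the remaining bits in uniform superposition. Compute the score, multiply by $-1$ if it exceeds $s$, and uncompute it. This takes two queries.

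The score exceeds $s$ exactly when $x_{\pi(s+1)}=z_{\pi(s+1)}$. Up to a global sign, the phase is therefore $(-1)^{x_{\pi(s+1)}}$. As in the Bernstein–Vazirani algorithm [3], Hadamard gates on the remaining bits produce the unit vector at position $\pi(s+1)$. One classical query with the first $s$ bits correct then determines $z_{\pi(s+1)}$. Repeating this $n$ times proves the upper bound.

When $\pi$ is the identity, the score oracle is a prefix oracle for $z$. The lower bound thus follows from Theorem 5.1 below. ∎

## 5 The Lower Bound

**Theorem 5.1.** *Let $y$ be uniform in $\{0,1\}^m$, let an algorithm make $T$ calls to a prefix oracle for $y$, and put $\delta:=27^T(4/5)^m$.*

*(a) The algorithm outputs $y$ with probability at most $\delta^2$.*

*(b) Replacing the unitaries $V_{x,m}$ by any other unitaries changes its acceptance probability by at most $\delta$.*

**Hard Distribution.** We keep the secret in $m$ additional qubits, initially in the state $|+\rangle^{\otimes m}$. An oracle call acts as $O=\sum_y|y\rangle\langle y|\otimes O_y$, and the algorithm's own unitaries do not touch these qubits. Measuring the final state reproduces the experiment with a uniformly random secret.

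**Levels.** For $0\le i\le m$, let $P_i$ project the secret qubits $i+1,\dots,m$ onto $|+\rangle$. In the range of $P_i$, the state of the algorithm depends on the first $i$ secret bits only. Put $Q_0=P_0$ and $Q_i=P_i-P_{i-1}$. These are orthogonal projectors that sum to the identity.

Let $E_k$ project onto the basis states in which the secret agrees with the current guess on the first $k$ bits.

**Lemma 5.2.** *For $i\le k$, we have $\|E_kP_i\|\le2^{-(k-i)/2}$.*

*Proof.* The operator is block diagonal in the query $x$, and each block is a tensor product over the secret qubits. On each qubit $j$ with $i<j\le k$, the factor is $|g(x)_j\rangle\langle g(x)_j|\cdot|+\rangle\langle+|$, which has norm $2^{-1/2}$. All other factors are projectors. ∎

The next lemma says that a single query is unlikely to skip many levels.

**Lemma 5.3.** *For $j>i$, we have $\|Q_jOQ_i\|\le2\cdot2^{-(j-1-i)/2}$.*

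*Proof.* Put $k=j-1\ge i$. Define $O'$ like $O$, but with $\min\{\operatorname{lcp}(g(x),y),k\}$ in place of $\operatorname{lcp}(g(x),y)$.

The unitary $O'$ does not involve the secret qubits after position $k$, so it commutes with $P_k$. Since $Q_i=P_kQ_i$ and $Q_jP_k=0$, we get $Q_jO'Q_i=0$. Moreover, $O$ and $O'$ agree on the range of $I-E_k$. Therefore
$$Q_jOQ_i=Q_j(O-O')E_kP_iQ_i.$$
The claim follows from $\|O-O'\|\le2$ and Lemma 5.2. ∎

### 5.1 The Potential Function

Let $\lambda=5/4$. The potential of a joint state $\psi$ is
$$\Phi(\psi):=\sum_{i=0}^m\lambda^i\|Q_i\psi\|.$$
Initially $\Phi=1$. The algorithm's own unitaries commute with every $Q_i$, so they preserve $\Phi$.

**Lemma 5.4.** *For every $\psi$, we have $\Phi(O\psi)\le27\,\Phi(\psi)$ and $\|E_m\psi\|\le\lambda^{-m}\Phi(\psi)$.*

*Proof.* By the triangle inequality,
$$\Phi(O\psi)\le\sum_i\Big(\sum_j\lambda^j\|Q_jOQ_i\|\Big)\|Q_i\psi\|.$$
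In the inner sum, the terms with $j\le i$ contribute at most $\lambda^i\cdot\lambda/(\lambda-1)=5\lambda^i$. By Lemma 5.3, those with $j>i$ contribute at most
$$2\lambda^{i+1}\sum_{d\ge0}(\lambda/\sqrt2)^d=\frac{2\lambda}{1-\lambda/\sqrt2}\,\lambda^i<22\lambda^i.$$
This proves the first claim.

For the second, Lemma 5.2 and $\lambda<\sqrt2$ give
$$\|E_m\psi\|\le\sum_i2^{-(m-i)/2}\|Q_i\psi\|\le\lambda^{-m}\Phi(\psi).\qquad\blacksquare$$

### 5.2 Concluding the Proofs of Theorems 5.1 and 1.1

*Proof of Theorem 5.1.* After $t$ queries the potential is at most $27^t$.

For (a), Lemma 5.2 and the second claim of Lemma 5.4 remain valid when the output register takes the place of the guess. The part of the final state in which the output equals $y$ thus has norm at most $27^T\lambda^{-m}=\delta$.

For (b), we use the hybrid argument of [2]. Let $\widetilde O$ be the modified oracle, so that $O-\widetilde O=(O-\widetilde O)E_m$. Let $\psi_t$ be the state just before query $t+1$ in the run with $O$. Replace the calls one at a time, starting with the last. The final states of the two runs are then at distance at most
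$$\sum_{t<T}2\|E_m\psi_t\|\le2\lambda^{-m}\sum_{t<T}27^t\le\delta.$$
The trace distance of two pure states is at most their Euclidean distance, so the acceptance probabilities differ by at most $\delta$. ∎

*Proof of Theorem 1.1.* Let $m=\lfloor n/2\rfloor$ and take the functions $F_{y,c}$. If $n$ is odd, they ignore the last element. By Lemma 3.3, Theorem 5.1 applies to both kinds of queries.

A minimizer of $F_{y,0}$ determines $y$. By part (a), it is found with probability at most $\delta^2$ on average over $y$. The minimum value of $F_{y,c}$ is $c$, so by part (b), computing it requires $\delta\ge1/3$.

In both cases, success probability $2/3$ forces $\delta\ge1/3$. Hence
$$T\ge\frac{m\ln(5/4)-\ln3}{\ln27}\ge\frac m{15}-1\ge\frac n{30}-2.$$
If $T\le n/40$, then $\delta=2^{-\Omega(n)}$, because $(\ln27)/40<\frac12\ln(5/4)$. ∎

## 6 Combining Many Games

Let $F_j=F_{y^j,c_j}$, for $j\in[k]$, be separate instances with $m$ pairs each, and let $U=5^m$. By Theorem 1.1 and Fact 2.1, computing $\min_jc_j$ takes
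$$\Omega(m\sqrt k)\tag{4}$$
quantum queries to the oracle $(j,X)\mapsto F_j(X)$.

We now give two ways to combine the $F_j$ into one submodular function $G$. In both, each value of $G$ depends on at most one value of one $F_j$, at a location determined by the query. An evaluation query to $G$ can therefore be simulated with two queries to this oracle.

**Theorem 6.1.** *For $M\ge n^3$, minimizing a submodular function on $n$ elements with integer values in $[0,M]$ needs $\Omega(\sqrt{n\min\{n,\log M\}})$ quantum evaluation queries.*

*Proof.* For large $n$, put
$$m=\min\{\lfloor n/2\rfloor-1,\ \lfloor\log_5(M/n^2)\rfloor\},\qquad k=\lfloor(n-1)/(2m+1)\rfloor.$$
Then $m=\Theta(\min\{n,\log M\})$ and $k=\Theta(n/m)$. Arrange the elements in layers
$$\{t_0\},B_1,\{t_1\},B_2,\dots,B_k,\{t_k\},$$
where $B_j$ is the ground set of $F_j$. Leftover elements are ignored.

Let $\mathcal I_j$ consist of the sets that contain all layers before $B_j$ and avoid all layers after it. These families are disjoint. Put $G_0(S)=F_j(S\cap B_j)$ for $S\in\mathcal I_j$, and $G_0(S)=U$ for all other sets.

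Let $\operatorname{inv}(S)$ count the pairs $(u,v)$ such that $u\notin S$, $v\in S$, and $u$ lies in an earlier layer than $v$. Define
$$G(S):=G_0(S)+2U\operatorname{inv}(S).$$
Since $\operatorname{inv}$ vanishes on each $\mathcal I_j$, the minimum of $G$ is $\min_jc_j$. Also, $0\le G\le Un^2\le M$.

We check (1) for two elements $u,v$.

- If they lie in different layers, $\operatorname{inv}$ satisfies (1) with slack $1$, and $G_0$ violates it by at most $2U$.
- If both lie in $B_j$, then $\operatorname{inv}$ satisfies (1) with equality. Either all four sets belong to $\mathcal I_j$, or none does. In the first case, (1) for $G_0$ follows from Lemma 3.1. In the second, the two sets containing exactly one of $u,v$ split $B_j$, so they belong to no $\mathcal I_{j'}$. On both, $G_0$ takes its largest possible value $U$, and (1) follows.

Thus $G$ is submodular. A minimizer yields the minimum value with one more query, so (4) gives the bound $\Omega(\sqrt{nm})$. ∎

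Under a parity constraint, all the games can share the same elements.

**Theorem 6.2.** *Given a set $K\subseteq[n]$, minimizing a submodular function over the sets $S$ with $|S\cap K|$ odd needs $\Omega(n^{3/2})$ quantum evaluation queries in the worst case.*

*Proof.* Let $m=\lfloor n/4\rfloor$. Split the ground set into a set $W$ of size $2m$, on which all $F_j$ are defined, and a set $K$ of size $k=n-2m$, which indexes them. For $X=S\cap W$, put
$$G(S):=\begin{cases}U|X|-U(2m+1)&\text{if }S\cap K=\emptyset,\\ F_j(X)&\text{if }S\cap K=\{j\},\\ U+U|W\setminus X|&\text{if }|S\cap K|\ge2.\end{cases}$$
The minimum over the feasible sets is $\min_jc_j$. It remains to check (1).

For two elements of $W$, it holds in each of the three cases.

For one element of $W$ and one of $K$, consider the marginal value of the former. It equals $U$ in the first case, lies in $[-U,U]$ in the second, and equals $-U$ in the third. So it never increases when an element of $K$ is added.

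For two elements of $K$, let $t$ be the number of other elements of $K$ in the set.

- If $t=0$, the left side of (1) is $0$ and the right side is nonnegative.
- If $t=1$, inequality (1) reduces to $F_j(X)\le U+U|W\setminus X|$.
- If $t\ge2$, it is an equality.

Hence $G$ is submodular, and (4) gives the bound $\Omega(n^{3/2})$. ∎

## References

[1] P. Afshani, M. Agrawal, B. Doerr, C. Doerr, K. G. Larsen, K. Mehlhorn. The query complexity of a permutation-based variant of Mastermind. *Discrete Applied Mathematics*, 2019.

[2] C. H. Bennett, E. Bernstein, G. Brassard, U. Vazirani. Strengths and weaknesses of quantum computing. *SIAM J. Comput.*, 1997.

[3] E. Bernstein, U. Vazirani. Quantum complexity theory. *SIAM J. Comput.*, 1997.

[4] D. Chakrabarty, A. Graur, H. Jiang, A. Sidford. Improved lower bounds for submodular function minimization. FOCS 2022.

[5] D. Chakrabarty, Y. T. Lee, A. Sidford, S. C. Wong. Subquadratic submodular function minimization. STOC 2017.

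[6] A. Ene, H. L. Nguyen. A faster strongly polynomial time algorithm for submodular function minimization. arXiv:2610.25403, 2026.

[7] A. Garg, R. Kothari, P. Netrapalli, S. Sherif. No quantum speedup over gradient descent for non-smooth convex optimization. ITCS 2021.

[8] A. Graur, T. Pollner, V. Ramaswamy, S. M. Weinberg. New query lower bounds for submodular function minimization. ITCS 2020.

[9] M. Grötschel, L. Lovász, A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. *Combinatorica*, 1981.

[10] Y. Hamoudi, P. Rebentrost, A. Rosmanis, M. Santha. Quantum and classical algorithms for approximate submodular function minimization. arXiv:1907.05378, 2019.

[11] P. Høyer, T. Lee, R. Špalek. Negative weights make adversaries stronger. STOC 2007.

[12] H. Jiang. Minimizing convex functions with rational minimizers. *J. ACM*, 2022.

[13] T. Lee, R. Mittal, B. W. Reichardt, R. Špalek, M. Szegedy. Quantum query complexity of state conversion. FOCS 2011.

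[14] T. Lee, M. Santha, S. Zhang. Quantum algorithms for graph problems with cut queries. SODA 2021; arXiv:2007.08285.

[15] R. Špalek. The multiplicative quantum adversary. CCC 2008.

[16] Y. Xu, S. Zhang, L. Li. Quantum algorithm for learning secret strings and its experimental demonstration. *Physica A*, 2023.
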